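\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\an}{\mathrm{an}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\newtheorem{conjx}[thmx]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Constructibility of Chow groups of zero-cycles over $p$-adic fields}
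\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n$ be a positive integer, possibly divisible by $p$. We prove that only finitely many groups $\CH_0(X_s)/n$ occur in an algebraic family of smooth proper varieties over a $p$-adic field, and that they are locally constant in the $p$-adic topology. The fibres may have arbitrary geometry and arbitrary reduction, and the groups are not assumed to be finite. In particular, the Fano varieties of a given dimension over a $p$-adic field have only finitely many Chow groups of zero-cycles. The proof shows that rational equivalence modulo $n$ is local on the Berkovich space.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Many invariants of a variety over a $p$-adic field $K$ are unchanged by a small perturbation of its equations. The first result of this kind goes back to Krasner and concerns varieties of dimension zero.

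\begin{thmx}\label{krasner}
Let $X\to S$ be a finite \'etale morphism of $K$-varieties. The isomorphism class of $X_s$ is a locally constant function of $s\in S(K)$, and it takes finitely many values.
\end{thmx}

We prove the analogue of both assertions for zero-cycles in every dimension. Koll\'ar \cite[Remark 4]{Kol} raised the continuity question for rationally connected fibres. We treat all smooth proper families, and we also control the fibres as they degenerate.

The difficulty is that rational equivalence is defined by curves of unbounded degree, and that a curve in $X_s$ usually does not deform to a nearby fibre $X_{s'}$. We do not try to deform it. Locally on the Berkovich space $X_s^{\an}$, the implicit function theorem gives maps to $X_{s'}$. They do not glue, but they agree as maps to the Chow group modulo $n$. We cut each rational equivalence into pieces that fit in the domains of these maps, and transport the pieces separately. Near the boundary of $S$ the fibres contain annuli of varying lengths, and the local maps are allowed to translate these annuli by $n$th powers.

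The argument applies equally to the groups $\SK_j$ of zero-cycles with coefficients in Milnor $K$-theory, where $\SK_0=\CH_0$. By a \emph{family} we mean a smooth proper morphism of $K$-varieties with geometrically connected fibres.

\begin{thm}\label{main}
Let $X\to S$ be a family over a $p$-adic field $K$.
\begin{enumerate}[(a)]
\item Let $s_0\in S(K)$ and $a\ge 0$. For all $s$ in a neighbourhood of $s_0$, we have
\[
\SK_j(X_s)/n\cong \SK_j(X_{s_0})/n
\]
for all $j\ge 0$ and all $n\ge 1$ not divisible by $p^{a+1}$.
\item Let $n\ge 1$. There is a finite partition of $S(K)$ into semi-algebraic subsets such that
\[
\SK_j(X_s)/n\cong \SK_j(X_{s'})/n
\]
for all $j\ge0$ whenever $s$ and $s'$ lie in the same subset.
\end{enumerate}
\end{thm}

Part (b) does not follow from (a), because $S(K)$ need not be compact. Applied to a Hilbert scheme, it says that only finitely many groups $\CH_0(X)/n$ occur among the smooth geometrically connected subvarieties of $\PP^N_K$ with a given Hilbert polynomial.

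Write $A_0\subset\CH_0$ for the subgroup of classes of degree zero. If the fibres are rationally connected, both parts hold for $A_0(X_s)$ itself (Corollary \ref{rc}). In particular the continuity of $A_0$ expected by Koll\'ar holds over $p$-adic fields.

\subsection{Relation with previous work}

For rationally connected varieties one can deform rational curves after attaching very free ones. In this way Koll\'ar obtains the following \cite[Theorem 3]{Kol}.

\begin{thmx}
In a smooth projective family of separably rationally connected varieties over a local field, the number of $R$-equivalence classes is upper semicontinuous.
\end{thmx}

He also proves that specialisation of zero-cycles is bijective when the reduction is smooth and separably rationally connected. This method needs rational curves, so it does not apply to a general family.

A second approach goes through an integral model. Saito and Sato \cite{SS} prove the following.

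\begin{thmx}\label{ss}
Suppose that $X$ has a regular projective model whose reduced special fibre has simple normal crossings. Then $A_0(X)$ is the direct sum of a finite group and a group divisible by every integer prime to $p$.
\end{thmx}

By Gabber's alterations, it follows that $\CH_0(X)/n$ is finite for every smooth projective $X$ when $p\nmid n$; see \cite{CTB}. For a model as in Theorem \ref{ss} and $p\nmid n$, Kerz, Esnault and Wittenberg \cite{KEW} compute the one-cycles on the model modulo $n$ from the special fibre. At the prime $p$ the expected picture is due to Colliot-Th\'el\`ene \cite{CT}.

\begin{conjx}\label{ct}
For $X$ smooth, projective and geometrically connected over $K$, the kernel of $A_0(X)\to\Alb_X(K)$ is the direct sum of a finite group and a divisible group.
\end{conjx}

Raskind and Spiess \cite{RS} prove it for products of curves whose Jacobians have a mixture of good ordinary and split multiplicative reduction. We do not prove Conjecture \ref{ct}, nor the finiteness of $\CH_0(X)/p$. Theorem \ref{main} is independent of both and uses no integral model. It shows that finiteness is automatically uniform in algebraic families, and that the conjecture is an open condition (Corollaries \ref{uniform} and \ref{open}).

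The counterpart of (a) for Galois representations is due to Kisin \cite{Kis}. Two of our techniques come from elsewhere. Cutting a Berkovich curve at points of type $3$ appears in Mehmeti's version \cite{Meh} of the patching of Harbater and Hartmann. Combining weak toroidalisation with a logarithmic Hensel lemma is Denef's method \cite{Den}, and Definition \ref{near} is modelled on his multiplicative residues.

\subsection{Outline}

In Section \ref{sec:glue} we prove that locally defined maps between proper varieties act on zero-cycles modulo $n$, provided that they are compatible on points (Theorem \ref{glue}).

In Section \ref{sec:log} we construct such maps between the fibres of a logarithmically smooth morphism. This gives a local form of the main result (Theorem \ref{local}).

In Section \ref{sec:end} we deduce Theorem \ref{main} and its corollaries.

\subsection{Preliminaries and notation}

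\subsubsection{Fields and varieties}
We fix a finite extension $K$ of $\Q_p$ and a uniformiser $\pi$, and normalise the valuation by $v(\pi)=1$. The letter $L$ denotes a finite extension of $K$. The absolute value of a tuple is the maximum of the absolute values of its entries. A variety is a separated scheme of finite type.

In Sections \ref{sec:glue} and \ref{sec:log} we fix $n\geq1$ and put
\[
\kappa=|p^2n|.
\]
The binomial series for $(1+T)^{1/n}$ converges on the disc $|T|<|pn|$, which contains the disc $|T|\le\kappa$.

\subsubsection{Zero-cycles}
For a proper variety $X$, let $X_{(i)}$ be its set of points of dimension $i$, and put
\[
\SK_j(X)=\operatorname{coker}\Big(\bigoplus_{y\in X_{(1)}}K^M_{j+1}(K(y))\xrightarrow{\ \partial\ }\bigoplus_{x\in X_{(0)}}K^M_j(K(x))\Big).
\]
We refer to \cite{Ros} for proper push-forward and for the module structure over $K_*^M(K)$. A point $x\in X(L)$ and an element $a\in K_j^M(L)$ give a class $\langle x,a\rangle\in\SK_j(X)$ by push-forward. For a morphism $\phi:C\to X$ from a smooth projective curve, we have
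\begin{equation}\label{rec}
\sum_{c\in C_{(0)}}\langle\phi(c),\partial_c\beta\rangle=0\qquad\text{for all }\beta\in K^M_{j+1}(K(C)).
\end{equation}

For $x,x'\in X(L)$ we write $x\equiv x'$ if $[x]-[x']\in n\CH_0(X_L)$. In that case $\langle x,a\rangle=\langle x',a\rangle$ in $\SK_j(X)/n$ for every $a$. The groups $\SK_j$ are birational invariants of smooth proper varieties \cite[Appendix RC]{KM}.

\subsubsection{Analytic spaces}
We use the following facts from \cite[\S\S3.4, 4.2]{Ber1} and \cite[Theorem 3.4.1]{Ber2}.
\begin{itemize}
\item The space $X^{\an}$ is Hausdorff and locally compact, and a proper morphism induces a proper map.
\item GAGA holds for coherent sheaves on a proper variety.
\item An \'etale morphism is a local isomorphism at each point where it induces an isomorphism of completed residue fields.
\item If $\rho>0$ is not in $p^{\Q}$, exactly one point of $\PP^{1,\an}$ satisfies $|T|=\rho$.
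\end{itemize}
An $L$-point of $X$ is said to lie in a subset of $X^{\an}$ if its image does.

All our uniformity statements come from one observation, which we call the \emph{compactness principle}: if an open set contains the intersection of a decreasing family of compact sets, then it contains one of them.

\subsubsection{Logarithmically smooth morphisms}
Let $X$ and $B$ be smooth varieties with simple normal crossings divisors $D$ and $E$, and let $f:X\to B$ satisfy $f^{-1}(E)\subset D$. We say that $f$ is \emph{log smooth} if
\[
f^*\Omega^1_B(\log E)\longrightarrow\Omega^1_X(\log D)
\]
is injective on the fibre at every point of $X$. This condition still holds if we replace $D$ by $f^{-1}(E)_{\mathrm{red}}$, and we always do so. In particular $f$ is smooth over $B\setminus E$.

We need the weak toroidalisation theorem \cite[Theorem 1.1]{ADK} in the following form. A dominant morphism of integral varieties over a field of characteristic zero becomes log smooth, for suitable $D$ and $E$, after proper birational modifications of its source and target.

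\section{Local maps and zero-cycles}\label{sec:glue}

\begin{defn}
Let $X$ and $Y$ be varieties and let $U\subset Y^{\an}$ be open. A morphism $r:U\to X^{\an}$ is a \emph{Nash map} if $r=g^{\an}\circ\sigma$, where $q:Z\to Y$ is an \'etale morphism of varieties, $g:Z\to X$ is a morphism, and $\sigma:U\to Z^{\an}$ is a section of $q^{\an}$.
\end{defn}

\begin{rmk}\label{nash}
The section $\sigma$ is an open immersion, since the diagonal of $q$ is one. Nash maps are stable under composition on either side with algebraic morphisms.

Suppose that $Y$ is smooth and that $r$ takes its values in a closed subvariety $X'\subset X$. Then $g$ maps every component of $Z$ that meets $\sigma(U)$ into $X'$, so $r$ is also a Nash map to $X'$.
\end{rmk}

This section is devoted to the following result.

\begin{thm}\label{glue}
Let $X$ and $Y$ be proper varieties. Let $(U_\alpha)$ be an open cover of $Y^{\an}$ and let $r_\alpha:U_\alpha\to X^{\an}$ be Nash maps. Suppose that $r_\alpha(y)\equiv r_{\alpha'}(y)$ for every $L$ and every $L$-point $y$ of $U_\alpha\cap U_{\alpha'}$. Then for every $j$ there is a homomorphism
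\[
\SK_j(Y)/n\longrightarrow\SK_j(X)/n
\]
which sends $\langle y,a\rangle$ to $\langle r_\alpha(y),a\rangle$ whenever $y$ lies in $U_\alpha$.
\end{thm}

\subsection{A local reciprocity law}

\begin{lem}\label{trunc}
Let $C$ be a smooth projective curve and let $P\subset C^{\an}$ be open. Let $\varphi\in K(C)^\times$ satisfy $|\varphi-1|\le\kappa$ on the topological boundary $\partial P$. There is $h\in K(C)^\times$ with the following property. In the completion of $K(C)$ at a closed point $c$, the element $h/\varphi$ is an $n$th power if $c\in P$, and $h$ is an $n$th power if $c\notin P$.
\end{lem}

\begin{proof}
The open set $N=\{|\varphi-1|<|pn|\}$ contains $\partial P$. On $N$ the binomial series gives an invertible analytic function $\psi$ with $\psi^n=\varphi$. The open sets
\[
U_1=P\cup N,\qquad U_2=(C^{\an}\setminus\overline P)\cup N
\]
cover $C^{\an}$, and their intersection is $N$. Let $\mathcal L$ be the line bundle whose sections are the pairs $(a_1,a_2)$ of functions on $U_1$ and $U_2$ with $a_2=\psi a_1$ on $N$.

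By GAGA, $\mathcal L$ is algebraic. Choose a generically nonzero rational section $(a_1,a_2)$. The pair $(\varphi^{-1},1)$ is a meromorphic section of $\mathcal L^{\otimes n}$ with finitely many poles, so it is also rational by GAGA. Let $h$ be the quotient of $(a_1^n,a_2^n)$ by $(\varphi^{-1},1)$. Then $h=\varphi a_1^n$ on $U_1$ and $h=a_2^n$ on $U_2$. The result follows, because $C$ and $C^{\an}$ have the same completed local rings at closed points.
\end{proof}

\begin{prop}\label{locrec}
Let $C$, $P$ and $\varphi$ be as in Lemma \ref{trunc}. Let $r$ be a Nash map from an open neighbourhood of $\overline P$ to a proper variety $X$. For every $\gamma\in K^M_j(K(C))$ we have
\[
\sum_{c\in P\cap C_{(0)}}\langle r(c),\partial_c\{\varphi,\gamma\}\rangle=0\quad\text{in }\SK_j(X)/n.
\]
\end{prop}

\begin{proof}
Write $r=g^{\an}\circ\sigma$, with $q:Z\to C$ \'etale. The morphisms $q$ and $g$ extend to the smooth compactification $C'$ of $Z$. The set $P'=\sigma(P)$ is open and $\sigma(\overline P)$ is compact, so $\partial P'\subset\sigma(\partial P)$.

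Apply Lemma \ref{trunc} to $P'$ and $q^*\varphi$ on each component of $C'$, and let $h$ be the resulting function. Modulo $n$, the residue of $\{h,q^*\gamma\}$ vanishes at every closed point outside $P'$. The closed points of $P'$ are the points $\sigma(c)$ with $c\in P$ closed, and $q$ identifies the completed local rings at $c$ and $\sigma(c)$. Thus the residue at $\sigma(c)$ equals $\partial_c\{\varphi,\gamma\}$ modulo $n$. We conclude by applying \eqref{rec} to $g:C'\to X$.
\end{proof}

\begin{cor}\label{disc}
Let $X$ be proper over $L$, and let $r$ be a Nash map to $X$ from an open subset $U$ of $\PP_L^{1,\an}$, with coordinate $\tau$.
\begin{enumerate}[(i)]
\item If $U$ contains the disc $|\tau|\le\kappa^{-1}$, then $r(0)\equiv r(1)$.
\item If $U$ contains the annulus $|\pi|^n\kappa\le|\tau|\le\kappa^{-1}$, then $r(1)\equiv r(\pi^n)$.
\end{enumerate}
\end{cor}

\begin{proof}
We apply Proposition \ref{locrec} over $L$, with $j=0$ and with $P$ defined by the corresponding strict inequalities. For (i) we take $\varphi=1-1/\tau$. For (ii) we take
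\[
\varphi=\frac{(1-\pi/\tau)^n}{(1-\pi^n/\tau)(1-1/\tau)^{n-1}}
=\frac{(1-\tau/\pi)^n}{(1-\tau/\pi^n)(1-\tau)^{n-1}}.
\]
The first expression gives $|\varphi-1|\le\kappa$ on the outer circle, and the second gives it on the inner circle. The divisor of $\varphi$ is supported in $P$ and is congruent to $[1]-[\pi^n]$ modulo $n$.
\end{proof}

\subsection{Cutting a rational equivalence}

\begin{lem}\label{cut}
Let $C$ be a connected smooth projective curve, let $\mathcal U$ be an open cover of $C^{\an}$, and let $\rho>0$ lie outside $p^{\Q}$. There is a finite set $\Sigma\subset C^{\an}$ such that:
\begin{enumerate}[(i)]
\item every point of $\Sigma$ is an absolute value on $K(C)$ whose value group contains $\rho$ and is contained in $p^{\Q}\rho^{\Q}$;
\item $C^{\an}\setminus\Sigma$ is a finite disjoint union of open sets, each of which has its closure in a member of $\mathcal U$.
\end{enumerate}
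\end{lem}

\begin{proof}
Each $g\in K(C)^\times$ defines a continuous function $|g|:C^{\an}\to[0,\infty]$. Given $\xi\ne\xi'$, there is a $g$ with $|g(\xi)|<|g(\xi')|$. Replacing $g$ by a suitable $\pi^ag^b$, we obtain $|g(\xi)|<\rho<|g(\xi')|$.

Let $\xi\in U\in\mathcal U$. Since the complement of $U$ is compact, there are finitely many functions $g_i$ with
\[
\xi\in V=\{\max_i|g_i|<\rho\}\subset\{\max_i|g_i|\le\rho\}\subset U.
\]
Cover $C^{\an}$ by finitely many such sets $V_1,V_2,\dots$. Let $\Sigma$ be the set of points at which one of the functions used to define them has absolute value $\rho$.

Constant functions contribute nothing to $\Sigma$. A nonconstant $g$ contributes the fibre of the finite morphism $g:C\to\PP^1$ over the point $|T|=\rho$. So $\Sigma$ is finite and satisfies (i). Each $V_i\cup\Sigma$ is closed. Hence the sets $V_i\setminus(\Sigma\cup V_1\cup\dots\cup V_{i-1})$ are open, and they give (ii).
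\end{proof}

\begin{proof}[Proof of Theorem \ref{glue}]
By hypothesis, the formula defines a homomorphism from $\bigoplus_{y\in Y_{(0)}}K_j^M(K(y))$ to $\SK_j(X)/n$. By transitivity of norms, the formula then holds for all $L$-points. We must show that this homomorphism kills the boundary of a symbol $\{\varphi,\gamma\}$ on a connected smooth projective curve $C\to Y$.

Choose $\rho_1,\rho_2>0$ such that $1,\log_p\rho_1,\log_p\rho_2$ are linearly independent over $\Q$. Apply Lemma \ref{cut} to the inverse image of the cover $(U_\alpha)$, once with $\rho_1$ and once with $\rho_2$. By (i), the resulting sets $\Sigma_1$ and $\Sigma_2$ are disjoint and contain no closed point.

The points of $\Sigma_1\cup\Sigma_2$ are distinct extensions of the absolute value of $K$, so they are inequivalent. Weak approximation gives a factorisation
\[
\varphi=\varphi_1\varphi_2,\qquad |\varphi_i-1|\le\kappa\ \text{ on }\Sigma_i .
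\]
Split the boundary of $\{\varphi_i,\gamma\}$ according to the partition of $C^{\an}\setminus\Sigma_i$. Each piece $P$ satisfies $\partial P\subset\Sigma_i$, and $\overline P$ maps into some $U_\alpha$. Its contribution therefore vanishes by Proposition \ref{locrec}, applied to the pullback of $r_\alpha$.
\end{proof}

\section{Logarithmically smooth families}\label{sec:log}

Let $f:(X,D)\to(B,E)$ be proper and log smooth, with $D=f^{-1}(E)_{\mathrm{red}}$. Let $s_0\in B(K)$. We prove the following.

\begin{thm}\label{local}
There are a compact open neighbourhood $\Omega$ of $s_0$ in $B(K)$ and a finite partition of $\Omega\setminus E(K)$ into semi-algebraic subsets such that
\[
\SK_j(X_s)/n\cong\SK_j(X_{s'})/n
\]
for all $j$ whenever $s$ and $s'$ lie in the same subset. If $s_0\notin E$, the partition can be taken to be trivial, with $\Omega$ depending on $n$ only through $|n|$.
\end{thm}

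\subsection{Charts}

After shrinking $B$, we may choose \'etale coordinates $t=(t_1,\dots,t_l)$ that vanish at $s_0$, with $E=\{t_1\cdots t_m=0\}$. Let $D_1,\dots,D_e$ be the components of $D$. Define an integer matrix $M$ by
\[
\operatorname{div}(f^*t_i)=\sum_k M_{ik}D_k\qquad(1\le i\le m).
\]
If $s_0\notin E$, then $m=e=0$. Choose an open neighbourhood $\BB'$ of $s_0$ in $B^{\an}$ on which $t$ is an open immersion, and a compact neighbourhood $\BB\subset\BB'$ of $s_0$.

Let $V\subset X$ be an affine open set on which each $D_k$ has an equation $\zeta_k$. Let $w_1,\dots,w_e$ be the coordinates of $\Gm^e$. On $V\times\Gm^e$ we define regular functions $z_k$ and $u_i$ by
\begin{equation}\label{mono}
z_k=\zeta_kw_k,\qquad t_i=u_i\prod_kz_k^{M_{ik}}\quad(i\le m),\qquad t_i=u_i\quad(i>m).
\end{equation}
The functions $u_1,\dots,u_m$ are units.

\begin{lem}\label{smooth}
The morphism $(z,u):V\times\Gm^e\to\A^{e+l}$ is smooth.
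\end{lem}

\begin{proof}
We work at a closed point. The logarithmic cotangent space there is the direct sum of that of $(V,D)$ and the span of the $d\log w_k$. The forms $d\log z_k$ project to a basis of the second summand. By log smoothness, the forms $d\log t_i$ for $i\le m$ and $dt_i$ for $i>m$ are independent in the first. By \eqref{mono}, all the $d\log z_k$ and $du_i$ are therefore independent.

Now take a linear relation among the $dz_k$ and $du_i$ in the ordinary cotangent space. Its image in the logarithmic cotangent space shows that it involves only those $dz_k$ for which $z_k$ vanishes at the point. These are independent, because $D$ has simple normal crossings.
\end{proof}

By Lemma \ref{smooth}, we can cover $X$ by finitely many such open sets $V_\alpha$, with equations $\zeta_{\alpha k}$, and choose further functions $y$ so that
\[
\Psi_\alpha=(z,u,y):V_\alpha\times\Gm^e\longrightarrow\A^d
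\]
is \'etale on an open set $W_\alpha$ containing $V_\alpha\times\{1\}$. Choose closed immersions $g_\alpha$ of the $V_\alpha$ into affine spaces. Since $f^{-1}(\BB)$ is compact, it is covered by the open sets $\{|g_\alpha|<\lambda\}\subset V_\alpha^{\an}$ for some $\lambda\ge1$. We put
\[
\KK_\alpha=\{|g_\alpha|\le\lambda\}\subset V_\alpha^{\an}.
\]
These sets are compact.

Consider the \'etale morphism
\[
V_\alpha\times W_\alpha\to V_\alpha\times\A^d,\qquad(x,\xi)\mapsto\big(x,\Psi_\alpha(\xi)-\Psi_\alpha(x,1)\big).
\]
It maps the graph of $x\mapsto(x,1)$ isomorphically onto $V_\alpha\times\{0\}$, so it is a local analytic isomorphism along this graph. It is injective on the compact part of the graph that lies over $\KK_\alpha$. Hence it is an open immersion on a neighbourhood of that part. Inverting it, we obtain a Nash map $\Theta_\alpha$ to $W_\alpha$, defined near $\KK_\alpha\times\{0\}$, with
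\begin{equation}\label{flow}
\Theta_\alpha(x,0)=(x,1),\qquad\Psi_\alpha(\Theta_\alpha(x,b))=\Psi_\alpha(x,1)+b.
\end{equation}
Let $\theta_\alpha$ be the component of $\Theta_\alpha$ in $V_\alpha$. We write $b=(b_z,b_u,b_y)$.

By the compactness principle, we can fix $\varepsilon_0>0$ such that, for every $\alpha$:
\begin{enumerate}[(C1)]
\item $\Theta_\alpha(x,b)$ is defined when $x\in\KK_\alpha$ and $|b|\le\varepsilon_0$;
\item if moreover $x$ lies over $\BB$, then $\theta_\alpha(x,b)$ lies over $\BB'$;
\item $|u_i(x,1)|>\varepsilon_0$ for all $x\in\KK_\alpha$ and $i\le m$.
\end{enumerate}

\begin{rmk}\label{fibre}
Let $s\in B(K)$ lie in $\BB'$. A point of $X^{\an}$ over $\BB'$ at which $t=t(s)$ belongs to $X_s^{\an}$. By (C2) and Remark \ref{nash}, to check that a map built from $\theta_\alpha$ is a Nash map to $X_s$, it will therefore suffice to compute $t$ along it.
\end{rmk}

\subsection{Neighbouring points}

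\begin{defn}\label{near}
Let $0<\eta<1$, and let $x,x'$ be $L$-points of $X\setminus D$. We write $x\sim_\eta x'$ if every $\KK_\alpha$ that contains one of the two points contains both, and for every such $\alpha$ and every $k$ we have
\[
|g_\alpha(x')-g_\alpha(x)|<\eta,\qquad
\frac{\zeta_{\alpha k}(x')}{\zeta_{\alpha k}(x)}\in\pi^{n\Z}\cdot\{w\in L:|w-1|<\eta\}.
\]
\end{defn}

This is an equivalence relation, by the ultrametric inequality. All the constants below are independent of $L$.

\begin{lem}\label{unif}
\begin{enumerate}[(i)]
\item For every $\varepsilon\in(0,\varepsilon_0]$ there is $\eta\in(0,1)$ with the following property. Let $x,x'$ be $L$-points of $\KK_\alpha$ with $|g_\alpha(x')-g_\alpha(x)|<\eta$, and let $w\in L^e$ satisfy $|w-1|<\eta$. Then $(x',w)=\Theta_\alpha(x,b)$ for some $b\in L^d$ with $|b|<\varepsilon$.
\item For every $\eta\in(0,1)$ there is $\varepsilon\in(0,\varepsilon_0]$ with the following property. Let $x\notin D$ be an $L$-point of $\KK_\alpha$, let $b\in L^d$ satisfy $|b|<\varepsilon$, and put $(x',w)=\Theta_\alpha(x,b)$. If $z_k(x',w)\in\pi^{n\Z}z_k(x,1)$ for all $k$, then $x\sim_\eta x'$.
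\end{enumerate}
\end{lem}

\begin{proof}
For (i), consider the compact subsets of $(V_\alpha\times V_\alpha\times\Gm^e)^{\an}$ defined by
\[
x,x'\in\KK_\alpha,\qquad |g_\alpha(x')-g_\alpha(x)|\le\eta,\qquad|w-1|\le\eta.
\]
As $\eta\to0$, they decrease to the set of points $(x,x,1)$ with $x\in\KK_\alpha$. The points $(x,\Theta_\alpha(x,b))$ with $|b|<\varepsilon$ form an open neighbourhood of this set, so the compactness principle applies.

For (ii), fix $\alpha'$ and let $c_k=\zeta_{\alpha'k}/\zeta_{\alpha k}$, which is a unit on $V_\alpha\cap V_{\alpha'}$. Consider the compact set of points $(x,b)$ such that $x\in\KK_\alpha$, $|b|\le\varepsilon$, and at least one of $x,x'$ lies in $\KK_{\alpha'}$. The open conditions
\[
x,x'\in V_{\alpha'}^{\an},\qquad|g_{\alpha'}(x')-g_{\alpha'}(x)|<\eta,\qquad
\Big|\frac{c_k(x')}{c_k(x)}-1\Big|<\eta,\qquad|w-1|<\eta
\]
hold at the points of this set where $b=0$. Hence they hold on the whole set when $\varepsilon$ is small. Since $\eta<\lambda$, both $x$ and $x'$ then lie in $\KK_{\alpha'}$. The remaining condition of Definition \ref{near} follows from
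\[
\frac{\zeta_{\alpha'k}(x')}{\zeta_{\alpha'k}(x)}=\frac{c_k(x')}{c_k(x)}\,w_k^{-1}\,\frac{z_k(x',w)}{z_k(x,1)}.\qedhere
\]
\end{proof}

\begin{prop}\label{same}
There is $\eta\in(0,1)$, depending on $n$ only through $|n|$, with the following property. If $s\in B(K)\setminus E(K)$ lies in $\BB$ and $x,x'\in X_s(L)$ satisfy $x\sim_\eta x'$, then $x\equiv x'$ on $X_s$.
\end{prop}

\begin{proof}
By Gordan's lemma, the integer points of $\ker M$ in each closed orthant of $\mathbb R^e$ form a finitely generated monoid. Choose generators for each orthant, and let $G\ge1$ bound the real absolute values of their entries. Let $\eta$ be given by Lemma \ref{unif}(i) for $\varepsilon=\varepsilon_0\kappa^G$.

Choose $\alpha$ with $x\in\KK_\alpha$, and write $z=z(x,1)$. By Definition \ref{near}, there are $\nu\in\Z^e$ and $w\in L^e$ with $|w-1|<\eta$ and
\[
z_k(x',w)=\pi^{n\nu_k}z_k.
\]
Thus $(x',w)=\Theta_\alpha(x,b)$ with $|b|<\varepsilon$.

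For $i\le m$, condition (C3) gives $|u_i(x',w)|=|u_i(x,1)|$. As $t(x)=t(x')$, equation \eqref{mono} gives first $M\nu=0$ and then $b_u=0$. Moreover,
\begin{equation}\label{small}
\max(|z_k|,|\pi^{n\nu_k}z_k|)=|(b_z)_k|<\varepsilon\qquad\text{if }\nu_k\ne0.
\end{equation}

Write $\nu=\nu^1+\dots+\nu^h$, where the $\nu^i$ are among the chosen generators for an orthant containing $\nu$. Put
\[
z_k^{(i)}=\pi^{n(\nu_k^1+\dots+\nu_k^i)}z_k,\qquad x_i=\theta_\alpha\big(x,(z^{(i)}-z,0,0)\big).
\]
If $\nu_k=0$, then all the $\nu_k^i$ vanish. Otherwise $|z_k^{(i)}|<\varepsilon$ for all $i$, by \eqref{small}. For $1\le i\le h$, consider the map
\[
\tau\longmapsto\theta_\alpha\Big(x,\big((z_k^{(i-1)}\tau^{\nu_k^i}-z_k)_k,\,0,\,0\big)\Big).
\]
When $\nu_k\ne0$ and $|\pi|^n\kappa\le|\tau|\le\kappa^{-1}$, we have
\[
|z_k^{(i-1)}\tau^{\nu_k^i}|\le\kappa^{-G}\max\big(|z_k^{(i-1)}|,|z_k^{(i)}|\big)<\varepsilon_0.
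\]
So the map is defined on a neighbourhood of this annulus. Since $M\nu^i=0$, equations \eqref{mono} and \eqref{flow} show that $t=t(s)$ along it. By Remark \ref{fibre} and Corollary \ref{disc}(ii), we obtain $x_{i-1}\equiv x_i$.

Finally, the map $\tau\mapsto\theta_\alpha(x,(b_z,0,\tau b_y))$ is defined near the disc $|\tau|\le\kappa^{-1}$, and it also satisfies $t=t(s)$. Corollary \ref{disc}(i) gives $x_h\equiv x'$. As $x_0=x$, this finishes the proof.
\end{proof}

\subsection{Transport between fibres}

\begin{prop}\label{transport}
Let $\eta\in(0,1)$. There are a compact open neighbourhood $\Omega\subset\BB$ of $s_0$ in $B(K)$ and a finite partition of $\Omega\setminus E(K)$ into semi-algebraic subsets with the following property. If $s$ and $s'$ lie in the same subset, then every point of $X_s^{\an}$ has an open neighbourhood $U$ with a Nash map $r:U\to X_{s'}^{\an}$ such that $r(x)\sim_\eta x$ for all $L$-points $x$ of $U$.

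If $s_0\notin E$, the partition is trivial and $\Omega$ does not depend on $n$.
\end{prop}

\begin{proof}
Let $\varepsilon$ be given by Lemma \ref{unif}(ii). Choose $\Omega\subset\BB$ so that $|t(s)|<\varepsilon$ on $\Omega$. For $s\in\Omega\setminus E(K)$, put $\mathbf v(s)=(v(t_i(s)))_{i\le m}\in\Z^m$.

To a point $\xi\in X_s^{\an}\cap\KK_\alpha$ we attach the integer vectors
\begin{equation}\label{vectors}
\omega=\big(\lfloor v(\zeta_{\alpha k}(\xi))\rfloor\big)_k,\qquad\delta=\mathbf v(s)-M\omega.
\end{equation}
The functions $\zeta_{\alpha k}$ and $u_i(\cdot,1)^{\pm1}$, for $i\le m$, are bounded on $\KK_\alpha$. By \eqref{mono}, there is therefore an integer $c\ge0$, independent of $s$, $\alpha$ and $\xi$, such that
\[
\omega_k\ge-c,\qquad -c\le\delta_i\le c,\qquad v(u_i(\xi,1))\ge-c\qquad(i\le m).
\]
Choose an integer $R\ge1$ with $|\pi|^{R-c}<\varepsilon$.

\smallskip
\emph{The partition.} We define the \emph{type} of $s$ to be the following data:
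\begin{itemize}
\item the classes modulo $\pi^R$ of the units $t_i(s)\pi^{-v(t_i(s))}$, for $i\le m$;
\item the set of all triples $\big(\delta,\ (\min(\omega_k,R))_k,\ \omega\bmod n\big)$, where $\delta\in\{-c,\dots,c\}^m$ and $\omega\in\Z_{\ge-c}^e$ satisfy $M\omega+\delta=\mathbf v(s)$.
\end{itemize}
The triples lie in a fixed finite set, so there are finitely many types.

The first datum records cosets of the group $\pi^{\Z}(1+\pi^R\mathcal O_K)$, which has finite index in $K^\times$. The second is given by first-order conditions on the valued field $K$. By quantifier elimination \cite{Mac,PR}, the points of a given type form a semi-algebraic set. If $m=e=0$, there is only one type, and $n$ plays no role in the choice of $\varepsilon$.

\smallskip
\emph{The maps.} Let $s$ and $s'$ have the same type, and let $\xi\in X_s^{\an}$. Choose $\alpha$ with $\xi\in V_\alpha^{\an}$ and $|g_\alpha(\xi)|<\lambda$. Define $\omega$ and $\delta$ by \eqref{vectors}. The corresponding triple also occurs for $s'$. Hence there is $\nu\in\Z^e$ such that
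\[
\mathbf v(s')=\mathbf v(s)+nM\nu,\qquad\text{and}\qquad\min(\omega_k,\omega_k+n\nu_k)\ge R\ \text{ if }\nu_k\neq0.
\]
For $i\le m$ we can then write
\[
t_i(s')=t_i(s)\,\pi^{n(M\nu)_i}\mu_i,\qquad\mu_i\in1+\pi^R\mathcal O_K.
\]

Define a morphism $b:X_s\cap V_\alpha\to\A^d$ by $b_y=0$ and
\[
b_z(x)_k=(\pi^{n\nu_k}-1)\zeta_{\alpha k}(x),\qquad
b_u(x)_i=\begin{cases}(\mu_i-1)u_i(x,1)&i\le m,\\ t_i(s')-t_i(s)&i>m.\end{cases}
\]
Our choices of $R$ and $\Omega$ give $|b(\xi)|<\varepsilon$. Thus
\[
U=\{x\in(X_s\cap V_\alpha)^{\an}:|g_\alpha(x)|<\lambda,\ |b(x)|<\varepsilon\}
\]
is an open neighbourhood of $\xi$. Put $r(x)=\theta_\alpha(x,b(x))$ on $U$.

By \eqref{flow}, passing from $(x,1)$ to $\Theta_\alpha(x,b(x))$ multiplies $z_k$ by $\pi^{n\nu_k}$. It multiplies $u_i$ by $\mu_i$ for $i\le m$, and replaces $u_i$ by $t_i(s')$ for $i>m$. So $t(r(x))=t(s')$ by \eqref{mono}, and $r$ is a Nash map to $X_{s'}$ by Remark \ref{fibre}. Lemma \ref{unif}(ii) gives $r(x)\sim_\eta x$.
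\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Take $\eta$ as in Proposition \ref{same}. Then take $\Omega$ and its partition as in Proposition \ref{transport}, and let $s$ and $s'$ lie in the same subset.

If two of the local maps $r_1,r_2$ are defined at an $L$-point $x$ of $X_s$, then $r_1(x)\sim_\eta x\sim_\eta r_2(x)$. Hence $r_1(x)\equiv r_2(x)$ on $X_{s'}$. Theorem \ref{glue} gives a homomorphism
\[
\SK_j(X_s)/n\longrightarrow\SK_j(X_{s'})/n.
\]
Exchanging $s$ and $s'$ gives a homomorphism in the other direction. Either composite sends $\langle x,a\rangle$ to $\langle x'',a\rangle$, where $x''$ lies in the same fibre as $x$ and $x''\sim_\eta x$. By Proposition \ref{same}, both composites are the identity. The last assertion of the theorem follows from the corresponding assertions of the two propositions.
\end{proof}

\section{Constructibility}\label{sec:end}

\subsection{Arbitrary families}

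\begin{proof}[Proof of Theorem \ref{main}]
If $S$ is smooth, (a) follows from Theorem \ref{local} with $E=\emptyset$, since $|n|$ takes only finitely many values.

In general, resolution of singularities and induction on dimension give a proper morphism $S'\to S$, with $S'$ smooth, that is surjective on $K$-points. Every point of $S'(K)$ over $s_0$ has a neighbourhood on which the required isomorphisms exist. The map $S'(K)\to S(K)$ is closed. So the union of these neighbourhoods contains the inverse image of a neighbourhood of $s_0$. This proves (a).

For (b) we use Noetherian induction. We may assume that $S$ is smooth and integral, and it suffices to treat a dense open subset of $S$. Compactify $X\to S$ to a morphism of integral proper varieties, and apply weak toroidalisation. We obtain a log smooth morphism $(X',D)\to(B,E)$ of proper varieties.

After shrinking $S$, we may identify it with an open subset of $B\setminus E$ over which every map $X'_s\to X_s$ is birational. Then $\SK_j(X_s)\cong\SK_j(X'_s)$ for all $s\in S(K)$. The compact space $B(K)$ is covered by finitely many of the neighbourhoods given by Theorem \ref{local}. We make them disjoint, and intersect their partitions with $S(K)$.
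\end{proof}

The next two examples show the limits of the statement.

\begin{ex}
Part (a) fails for divisors. Let $E_s$ be the Legendre family of elliptic curves, and put $X_s=E_{s_0}\times E_s$. Then
\[
\Pic(X_s)\cong\Pic(E_{s_0})\oplus\Pic(E_s)\oplus\Hom_K(E_{s_0},E_s).
\]
Modulo $n$, the first two summands are finite and locally constant. The third is free and nonzero at $s_0$, and it vanishes outside a countable set. So $\Pic(X_s)/n$ is not locally constant at $s_0$ for any $n>1$.
\end{ex}

\begin{ex}
The partition in (b) must depend on $n$. The Tate curve with parameter $\pi^k$ has $\CH_0\cong\Z\oplus\mathcal O_K^\times\oplus\Z/k$, and all these curves belong to the Weierstrass family.
\end{ex}

\begin{cor}\label{uniform}
Let $X\to S$ be a family and let $n\ge1$. The set of $s\in S(K)$ for which $\CH_0(X_s)/n$ is finite is open, closed and semi-algebraic. The order of $\CH_0(X_s)/n$ is bounded on this set.
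\end{cor}

\begin{proof}
The set is open and closed by (a). The other assertions follow from (b).
\end{proof}

For projective fibres this set is all of $S(K)$ when $p\nmid n$, and Conjecture \ref{ct} predicts the same for every $n$.

\subsection{Rationally connected varieties}

\begin{cor}\label{rc}
Let $X\to S$ be a projective family with geometrically rationally connected fibres. The isomorphism class of $A_0(X_s)$ is locally constant on $S(K)$ and takes finitely many values. In particular, only finitely many groups occur as $\CH_0(X)$ for smooth Fano varieties $X$ of a given dimension over $K$.
\end{cor}

\begin{proof}
Over a generic point of $S$, a positive multiple of the diagonal is rationally equivalent to the sum of two cycles \cite{BS}. The first is pulled back from a zero-cycle on the second factor, and the second is supported over a divisor of the first factor. This relation spreads out over a nonempty open set, and there the same multiple kills $A_0(X_s)$. By Noetherian induction, a single integer $n\ge1$ kills $A_0(X_s)$ for every $s\in S(K)$. Hence
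\[
\CH_0(X_s)/n\cong A_0(X_s)\oplus\Z/n.
\]
An abelian group of finite exponent is a direct sum of cyclic groups of prime power order, with uniquely determined multiplicities. So we may cancel $\Z/n$ and apply Theorem \ref{main}.

Smooth Fano varieties of a given dimension are geometrically rationally connected and bounded \cite{KMM}. Using a fixed anticanonical multiple, all those defined over $K$ occur as fibres over $K$-points of one family, whose base is open in a finite union of Hilbert schemes.
\end{proof}

\subsection{The Albanese kernel}

\begin{cor}\label{open}
Let $X\to S$ be a projective family. The set of $s\in S(K)$ for which $X_s$ satisfies Conjecture \ref{ct} is open.
\end{cor}

\begin{proof}
Put $r=[K:\Q_p]\dim\Alb_{X_s}$, which is locally constant in $s$. The Jacobian of a smooth curve section surjects onto $\Alb_{X_s}$, so the image of $A_0(X_s)$ in $\Alb_{X_s}(K)$ is open. By \cite{Mat}, this image is the product of $\Z_p^r$ and a finite group.

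Let $T_s\subset A_0(X_s)$ be the inverse image of that finite group. It contains the Albanese kernel as a subgroup of finite index. So Conjecture \ref{ct} holds for $X_s$ if and only if $T_s$ has a divisible subgroup of finite index. The quotient $\CH_0(X_s)/T_s\cong\Z\oplus\Z_p^r$ is torsion-free, so for every $n$ we have an exact sequence
\begin{equation}\label{alb}
0\to T_s/n\to\CH_0(X_s)/n\to\Z/n\oplus(\Z_p/n)^r\to0.
\end{equation}

Suppose that the conjecture holds at $s_0$. Choose $n_0$ such that $n_0T_{s_0}$ is divisible and of finite index. By Theorem \ref{main}(a), one neighbourhood of $s_0$ works simultaneously for $n_0$ and for all the integers $n_0\ell$ with $\ell$ prime. For $s$ in this neighbourhood, \eqref{alb} gives
\[
|T_s/n_0\ell|=|T_{s_0}/n_0\ell|=|T_{s_0}/n_0|=|T_s/n_0|<\infty
\]
for every prime $\ell$. Therefore $n_0T_s$ is divisible and of finite index in $T_s$.
\end{proof}

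\end{document}
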